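\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}

\title{The Price of Determinism: Greedy Is Optimal in Queries\\ and in Adaptivity for Submodular Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The greedy algorithm maximizes a monotone, submodular function over sets of size $k$ to within $\rho_k=1-(1-1/k)^k$, using $nk$ queries in $k$ adaptive rounds. We prove that no deterministic algorithm matches this ratio with asymptotically fewer queries or rounds, once $n\ge k^{10}$. First, ratio $\rho_k-k^{-5}$ requires $\Omega(nk)$ queries, although a randomized algorithm reaches it with $O(n\log k)$. Second, ratio $1-1/e-\eps$ requires $\Omega(1/\eps)$ rounds of polynomially many queries, for every $\eps\ge1/k$. In particular, the deterministic adaptive complexity of ratio $1-1/e$ is $\Theta(k)$. Third, ratio $1-1/e$ requires $\Omega(n\sqrt k/\log^9k)$ queries. It follows that a deterministic linear-time algorithm with ratio $1-1/e-\eps$ must depend polynomially on $1/\eps$, whereas the dependence of stochastic greedy is logarithmic. To our knowledge, these are the first superlinear query lower bounds for any ratio that greedy attains.
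\end{abstract}

\section{Introduction}\label{sec:intro}

Let $f$ be a nonnegative set function on a ground set $\N$ of size $n$. It is \emph{monotone} if adding an element never lowers its value, and \emph{submodular} if the gain from adding an element never grows as the set grows. Given such a function through a value oracle, we consider the problem
\[
\text{maximize } f(S)\quad\text{subject to } |S|\le k. \tag{SM}
\]
An algorithm for SM is judged by its approximation ratio, by its number of queries, and by its \emph{adaptivity}. The last is the number of rounds it needs if the queries of a round may depend only on the answers from earlier rounds~\cite{BS18}.

The greedy algorithm~\cite{NWF78} has ratio $\rho_k=1-(1-1/k)^k=1-1/e+\Theta(1/k)$, with $O(nk)$ queries and $k$ rounds. Its ratio is essentially the best possible~\cite{NW78}, so later work has concentrated on its cost. For fixed $\eps$, ratio $1-1/e-\eps$ is now available with $O(n)$ queries~\cite{MBK15,BFS15,Kuh21,LFKK22} and with $O(\log n)$ rounds~\cite{BRS19,EN19,FMZ19}. The algorithm LS+PGB of Chen, Dey and Kuhnle~\cite{CDK21} achieves both at once and is fast in practice.

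Each of these algorithms gives something up. The deterministic ones lose $\eps$ in the ratio and make $O(n/\eps)$ queries. Recovering $1-1/e$ takes $\eps=\Theta(1/k)$, at which point they cost as much as greedy. Stochastic greedy~\cite{MBK15} makes only $O(n\log(1/\eps))$ queries, but its guarantee holds in expectation. The parallel algorithms above are randomized as well. No known query lower bound explains this state of affairs, since none exceeds $n$. We therefore ask: \emph{can a deterministic algorithm keep the guarantee of greedy at a lower cost than greedy?}

\subsection{Contributions}

\begin{table}[t]
\caption{Upper bounds (top) and lower bounds (bottom) for SM. The symbol $\dagger$ marks a randomized algorithm, or a lower bound that also covers randomized algorithms. Theorems~\ref{thm:greedy}--\ref{thm:queries} assume $n\ge k^{10}$.}\label{tab}
\begin{center}\small
\begin{tabular}{llll}\toprule
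Reference & Ratio & Queries & Adaptivity\\\midrule
Greedy \cite{NWF78} & $\rho_k$ & $O(nk)$ & $k$\\
Threshold greedy \cite{Kuh21,LFKK22} & $1-1/e-\eps$ & $O(n/\eps)$ & \\
Stochastic greedy \cite{MBK15} $\dagger$ & $\rho_k-\eps$ & $O(n\log(1/\eps))$ & $k$\\
LS+PGB \cite{CDK21} $\dagger$ & $1-1/e-\eps$ & $O(n/\eps^2)$ & $O(\log(n/\eps)/\eps^2)$\\\midrule
Peng, Rubinstein \cite{PR25} $\dagger$ & constant & $n/\mathrm{polylog}(n)$ & \\
Li, Liu, Vondr\'ak \cite{LLV20} $\dagger$ & $1-1/e-\eps$ & & $\Omega(\min\{1/\eps,(\log^2 n/\eps)^{1/3}\})$\\
Theorem~\ref{thm:greedy} & $\rho_k-k^{-5}$ & $\Omega(nk)$ & \\
Theorem~\ref{thm:rounds} & $1-1/e-\eps$ & & $\Omega(1/\eps)$\\
Theorem~\ref{thm:queries} & $1-1/e-1/k$ & $\Omega(n\sqrt k/\log^9k)$ & \\\bottomrule
\end{tabular}
\end{center}
\end{table}

We answer this question in the negative with three lower bounds (Table~\ref{tab}). They are unconditional. The algorithm may query infeasible sets, receives exact values, and has unlimited computation.

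Our first contribution is that ratio $\rho_k-k^{-5}$ requires $\Omega(nk)$ deterministic queries (Theorem~\ref{thm:greedy}). Thus neither lazy evaluation~\cite{Min78} nor any other deterministic method saves more than a constant factor over greedy in the worst case. In contrast, each step of stochastic greedy closes a $(1-\eps)/k$ fraction of the remaining gap in expectation~\cite{MBK15}, which gives ratio $\rho_k-\eps$. With $\eps=k^{-5}$ it makes $O(n\log k)$ queries, so randomization saves a factor $\Omega(k/\log k)$.

Our second contribution is that ratio $1-1/e-\eps$ requires $\Omega(1/\eps)$ deterministic rounds for every $\eps\ge1/k$, with any polynomial number of queries (Theorem~\ref{thm:rounds}). At $\eps=1/k$ this matches the $k$ rounds of greedy. For such small $\eps$, the previous lower bound had exponent $1/3$~\cite{LLV20}.

Finally, the query cost remains superlinear below $1-1/e$: ratio $1-1/e-1/k$ requires $\Omega(n\sqrt k/\log^9k)$ deterministic queries (Theorem~\ref{thm:queries}). Stochastic greedy therefore cannot be derandomized without an exponential loss in its dependence on $\eps$ (Corollary~\ref{cor:eps}). Unlike the first two bounds, this one is not known to be tight.

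\subsection{Additional Related Work}

\textbf{Query Lower Bounds.} Nemhauser and Wolsey~\cite{NW78} showed that, for fixed $k$, no algorithm with $O(n)$ queries exceeds $\rho_k$. Their result concerns beating greedy and leaves open the cost of matching it. For a constant ratio, $\Omega(n/k)$ queries are necessary~\cite{Kuh21,LFKK22}, and so are $\Omega(n/\log n)$ when $k$ is a suitable constant fraction of $n$~\cite{LFKK22}. Peng and Rubinstein~\cite{PR25} obtained a nearly linear bound for all $k=o(n)$.

\textbf{Adaptivity Lower Bounds.} Balkanski and Singer~\cite{BS18} proved that a constant ratio needs $\Omega(\log n/\log\log n)$ rounds. Li, Liu and Vondr\'ak~\cite{LLV20} proved that the number of rounds grows polynomially as the ratio approaches $1-1/e$. Both fix a random layered instance in advance, so both apply to randomized algorithms. Our instances are built in response to the queries.

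\textbf{Derandomization.} Buchbinder and Feldman showed that randomness is not needed for the optimal ratio in unconstrained maximization~\cite{BF16}, nor for ratio $1-1/e-\eps$ under a matroid constraint~\cite{BF24}. In both cases the deterministic algorithm makes more queries than its randomized counterpart, as do the recent algorithms of Terao~\cite{Ter26}. We show that some overhead is unavoidable already for a cardinality constraint.

\textbf{Borrowed Ideas.} All three of our instances perturb the hard function of~\cite{NW78}. Hiding an optimum behind a function that looks symmetric goes back to that paper and to~\cite{FMV11,Von13}, and adding a small penalty to an instance with threshold $1-1/e$ is the approach of~\cite{LLV20}. Our soft minima are the usual exponential-weights potentials. The new ingredients are a penalty that depends on \emph{when} a set is first queried, and a way to plant the optimum after all answers have been given.

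\textbf{Notation and Conventions.} Write $\lambda=1-1/k$, $X+y=X\cup\{y\}$ and $(a)_+=\max\{a,0\}$. For a set function $F$ and $y\notin X$, let $\partial_yF(X)=F(X+y)-F(X)$. A bound on $|\partial F|$ or $|\partial^2F|$ refers to all differences $\partial_yF$, or all $\partial_y\partial_zF$ with $y\ne z$. Throughout, $k$ exceeds a sufficiently large constant, and
\[
s=\lceil16k\ln k\rceil,\qquad \eta=k^{-7}.
\]
Our hard functions have the form $f=1-\max\{R,\eta\}$, where $R$ is nonincreasing and supermodular and $R(\emptyset)=1$. Such an $f$ is a truncation of $1-R$, so it is monotone and submodular, with $f(\emptyset)=0$.

A query is \emph{small} if it has at most $s$ elements. Every other query is answered $1-\eta$, and $\Q$ denotes the family of small queries. At a cost of two queries and two rounds, we assume that the algorithm first queries $\emptyset$, repeats no query, and outputs a set of size exactly $k$ that it has queried. An algorithm about to exceed its budget is stopped and outputs an arbitrary set; this does not affect its runs on valid instances. For a uniformly random $k$-set $O$ and a fixed set $Z$, we use the bound
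\begin{equation}\label{eq:tail}
\Pr(|O\cap Z|\ge t)\le\binom kt\left(\frac{|Z|}{n}\right)^t\le\left(\frac{k|Z|}{n}\right)^t .
\end{equation}

\textbf{Organization.} Section~\ref{sec:greedy} proves the $\Omega(nk)$ bound. Section~\ref{sec:plant} states the planting lemma, which is applied to adaptivity in Section~\ref{sec:rounds} and to queries in Section~\ref{sec:queries}. Two technical proofs are given in Appendices~\ref{apx:plant} and~\ref{apx:D}.

\section{The Query Complexity of Greedy Is Optimal}\label{sec:greedy}

\begin{theorem}\label{thm:greedy}
Let $k$ be sufficiently large and $n\ge k^{10}$. Every deterministic algorithm for SM with ratio at least $\rho_k-k^{-5}$ makes more than $nk/200$ queries on some instance.
\end{theorem}

\textbf{Overview.} Fix a $k$-set $O$. The function of~\cite{NW78} corresponds to $R(X\cup A)=\lambda^{|X|}(1-|A|/k)$, for $X\subseteq\N\setminus O$ and $A\subseteq O$. On sets with at most one element of $O$ it equals $\lambda^{|S|}$, so an algorithm that never finds two such elements obtains exactly $\rho_k$.

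We perturb the answers by a small multiple of a score $u$. Every element of a query lowers the score by $1$, and every phase of $n/16$ queries raises the score of all later queries by $4$. An algorithm with few phases ends with a negative score. On the other hand, one phase can examine only a small fraction of the extensions $X+y$ of a set $X$. Most extensions are queried later or never, and so they score higher than $X$. This is what we need to fit an optimum behind the answers.

\subsection{The Adversary}

Split the queries into phases $j=0,\dots,J-1$ of $\lfloor n/16\rfloor$ queries each, where $J=\lfloor k/8\rfloor$. This accommodates $nk/200+2$ queries. Call a small query $Q$ \emph{stale} if at least $n/k^5$ small sets $Q+y$ were queried in earlier phases. For a small query $Q$ in phase $j$, let
\[
u(Q)=\begin{cases}-s&\text{if $Q$ is stale},\\ 4j-|Q|&\text{otherwise.}\end{cases}
\]
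The answer is $1-\max\{r(Q),\eta\}$, where $r(S)=\lambda^{|S|}(1-\delta u(S))$ and $\delta=1/(16k^4s)$.

\begin{lemma}\label{lem:O}
After the run, there is a $k$-set $O$ with the following properties.
1) Every $Q\in\Q$ contains at most one element of $O$, and a stale query contains none.
2) For every $X\in\Q$ that is not stale, at most one $o\in O$ has $X+o\in\Q$ queried in an earlier phase than $X$.
3) For every $X\in\Q$, fewer than $k/2$ elements $o\in O$ have $X+o\in\Q$ queried in the same phase as $X$.
\end{lemma}
\begin{proof}
Choose $O$ uniformly at random and apply Inequality~\eqref{eq:tail}. Since $|\Q|\le nk$, there are at most $nks$ pairs $(X,y)$ with $y\notin X$ and $X+y\in\Q$. Hence there are at most $k^6s$ stale queries, and Property 1 fails with probability at most $nk(ks/n)^2+k^6s\cdot ks/n=o(1)$.

Let $a_X$ and $b_X$ count the small extensions of $X$ queried in earlier phases and in the same phase, respectively. Each of these counts sums over $X$ to at most $nks$. If $X$ is not stale then $a_X<n/k^5$, so Property 2 fails with probability at most
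\[
\sum_{X\text{ not stale}}(ka_X/n)^2\le k^2\cdot k^{-5}\cdot ks=o(1).
\]
Since $b_X\le n/16$, Property 3 fails with probability at most $\sum_X2^k(b_X/n)^{k/2}\le 2^k16^{1-k/2}ks=o(1)$.
\end{proof}

Fix such an $O$. For $X\subseteq\N\setminus O$ and $o\in O$, extend $u$ by setting $u(X)=-s$ if $X\notin\Q$, and $u(X+o)=k$ if $X+o\notin\Q$. All values of $u$ lie in $[-s,k]$.

\begin{lemma}\label{lem:avg}
For every $X\subseteq\N\setminus O$, it holds that $\sum_{o\in O}u(X+o)\ge k\,u(X)$.
\end{lemma}
\begin{proof}
This is clear if $u(X)=-s$. Otherwise $X$ is a query that is not stale, made in some phase $j$, and $u(X)\le4J\le k/2$. If $X+o\notin\Q$, then $\partial_ou(X)\ge3$. If $X+o\in\Q$ was queried in phase $j'$, it is not stale by Property 1, so $\partial_ou(X)=4(j'-j)-1$. Properties 2 and 3 now give
\[
\sum_{o\in O}\partial_ou(X)\ge-(4J+1)-\frac k2+3\left(\frac k2-1\right)\ge0.\qedhere
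\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:greedy}}

For $X\subseteq\N\setminus O$ and $A\subsetneq O$, define
\begin{equation}\label{eq:affine}
R(X\cup A)=r(X)+\sum_{o\in A}\partial_or(X),
\end{equation}
and let $R(X\cup O)=0$. For every $A\subseteq O$,
\begin{equation}\label{eq:near}
R(X\cup A)=\lambda^{|X|}\left(1-\frac{|A|}k+E\right)\quad\text{with}\quad|E|\le2k\delta s=\frac1{8k^3}.
\end{equation}

\textbf{Supermodularity.} By~\eqref{eq:near}, the terms $E$ change a second difference at $X\cup A$ by at most $\lambda^{|X|}/(2k^3)$. For two elements outside $O$ and $A\ne O$, the main term is $\lambda^{|X|}(1-|A|/k)/k^2\ge\lambda^{|X|}/k^3$; for $A=O$ the difference is zero. For one element outside $O$ and one inside, the main term is $\lambda^{|X|}/k^2$.

It remains to treat two elements of $O$. The right side of~\eqref{eq:affine} is affine in $A$, and at $A=O$ it equals
\[
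-\delta\lambda^{|X|+1}\Big(\sum_{o\in O}u(X+o)-k\,u(X)\Big),
\]
which is at most $0$ by Lemma~\ref{lem:avg}. Raising the value at $A=O$ to $0$ preserves supermodularity in $A$.

\textbf{Monotonicity.} By~\eqref{eq:near}, $\partial_oR<0$ for $o\in O$. For $y\notin O$, supermodularity gives $\partial_yR(X\cup A)\le\partial_yR(X\cup O)=0$.

\textbf{Consistency.} Since $u(\emptyset)=0$, we have $R(\emptyset)=1$. Every small query has at most one element of $O$, so $R=r$ on $\Q$. If $|S|>s$, then $R(S)\le r(S\setminus O)\le2\lambda^{s-k}\le\eta$. Thus $f=1-\max\{R,\eta\}$ is a valid instance that agrees with every answer.

\textbf{Approximation Ratio.} We have $f(O)=1-\eta$. The output $S$ has $u(S)\le4J-k\le-k/2$, so $f(S)\le1-\lambda^k(1+\delta k/2)\le\rho_k-\delta k/8$. As $\delta k=\Theta(k^{-4}/\log k)$, the ratio is less than $\rho_k-k^{-5}$. \qed

\section{Planting an Optimum Behind Smooth Answers}\label{sec:plant}

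To push the ratio below $1-1/e$, the perturbation must be scaled by $\delta=\Omega(1/k^2)$. This is as large as the second differences of $\lambda^{|S|}$, so the score $u$ must now be smooth. A further difficulty is that a set may contain many elements of $O$, and irregularities in their gains add up.

The next lemma isolates what is needed. Informally, $v_o$ is the gain in score from element $o$, as far as the answers determine it. The function $\sigma_o$ is a slowly varying lower bound on $v_o$, which may fail for a few elements at a time.

\begin{lemma}[Planting]\label{lem:plant}
For every integer $q\ge1$ there is $c_q\in(0,1)$ such that the following holds. Let $\eps\ge1/k$, $K\ge2$, $h\ge1$ and $\zeta>0$ satisfy
\begin{equation}\label{eq:params}
K^2\le\zeta k\qquad\text{and}\qquad\eps k\cdot Kh\zeta\le c_q .
\end{equation}
Let $u:2^\N\to\mathbb R$ satisfy $u(\emptyset)=0$, $|\partial u|\le K$ and $|\partial^2u|\le\zeta$, and put
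\begin{equation}\label{eq:r}
r(S)=\lambda^{|S|}e^{-\delta u(S)},\qquad\delta=8(q+2)\eps/k .
\end{equation}
Let $\Q$ be a family of sets and $O$ a $k$-set with $|Q\cap O|\le q$ for all $Q\in\Q$. Suppose there are functions $v_o,\sigma_o:2^{\N\setminus O}\to[-K,K]$, for $o\in O$, such that
\begin{enumerate}
\item[(P1)] $|\partial v_o|\le\zeta$, and $v_o(Q\setminus O)=\partial_ou(Q\setminus O)$ whenever $o\in Q\in\Q$;
\item[(P2)] for every $X$, at most $h$ elements $o\in O$ have $v_o(X)<\sigma_o(X)$;
\item[(P3)] $\sum_{o}\sigma_o(X)\ge3k/2$ for every $X$, and $|\partial\sigma_o|\le\sqrt{\zeta/k}$, $|\partial^2\sigma_o|\le\zeta/k$.
\end{enumerate}
Then there is a monotone, submodular $f$ with $f(\emptyset)=0$ and the following properties.
1) $f(Q)=1-\max\{r(Q),\eta\}$ for all $Q\in\Q$.
2) $f(S)=1-\eta$ whenever $|S|>s$.
3) If $S\in\Q$, $|S|=k$ and $u(S)\le-k/2$, then $f(S)<(1-1/e-\eps)f(O)$.
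\end{lemma}

The proof is in Appendix~\ref{apx:plant}. In the next two sections, the adversary answers a small query $Q$ with $1-\max\{r(Q),\eta\}$, for $r$ as in~\eqref{eq:r}. Its task is to give the output a score of at most $-k/2$ while meeting the hypotheses of the lemma.

\section{The Adaptivity of Greedy Is Optimal}\label{sec:rounds}

\begin{theorem}\label{thm:rounds}
For every integer $c\ge1$ there is $\gamma>0$ such that the following holds whenever $1/k\le\eps\le\gamma$ and $n\ge k^{10}$. Every deterministic algorithm for SM with ratio $1-1/e-\eps$ that makes at most $n^c$ queries needs more than $\gamma/\eps$ adaptive rounds.
\end{theorem}

\textbf{Overview.} We measure how well a set is predicted by the queries of a round, in units of $\log n$ bits. A query of that round costs $O(c)$ units regardless of its size. Yet for any set, nearly every new element costs at least half a unit. Charging $O(c)$ units per round gives a score that is low on all queries and rises along nearly every extension. Random subsampling then makes the score smooth.

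\subsection{The Adversary}

Suppose the algorithm uses $J\le\gamma/\eps$ rounds. With the queries for $\emptyset$ and for the output, the rounds are $0,\dots,J+1$, and $J+2\le3\gamma/\eps\le k$. Set
\[
q=h=10(c+1),\qquad K=15,\qquad\zeta=\frac{c_q}{Kh\,\eps k},\qquad p=\frac1{16(6/\zeta+q)} .
\]
For small $\gamma$, Condition~\eqref{eq:params} holds. Also, $1/p=O(\eps k)$, with a constant depending only on $c$.

Let $\Q_j$ consist of $\emptyset$ and the small queries of round $j$. Define
\[
D_j(S)=-\log_n\Big(\frac1{|\Q_j|}\sum_{Q\in\Q_j}n^{-|S\setminus Q|}\Big),\qquad
T(S)=\min_{0\le j\le J+1}\big((c+1)j+D_j(S)\big).
\]
Let $S_p$ contain each element of $S$ independently with probability $p$. The score is
\[
u(S)=\frac{16}p\,\mathbb E[T(S_p)]-|S| .
\]

The adversary can evaluate this score in time to answer. Indeed, if $S\subseteq Q\in\Q_i$, then $D_i(S)\le\log_n|\Q_i|\le c+1$. Since every $D_j$ is nonnegative, the terms $j>i$ do not affect $T(S)$. Hence $u(Q)$ is determined by rounds $0,\dots,i$. The same bound shows that, for small $\gamma$, the output $S$ satisfies
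\[
u(S)\le16(c+1)(J+2)/p-k\le-k/2 .
\]

\begin{lemma}\label{lem:dim}
It holds that $u(\emptyset)=0$, $-1\le\partial u\le15$ and $|\partial^2u|\le16p$. Moreover, for every $X$, the set $Z(X)=\{y\notin X:\partial_yu(X)<3\}$ has at most $n^{3/4}$ elements.
\end{lemma}
\begin{proof}
We have $T(\emptyset)=0$. Fix $Y$ and $j$, and draw $Q\in\Q_j$ with probability proportional to $n^{-|Y\setminus Q|}$. For $y\notin Y$,
\[
n^{-\partial_yD_j(Y)}=\Pr(y\in Q)+\Pr(y\notin Q)/n .
\]
The right side lies in $[1/n,1]$, and its sum over $y$ is at most $s+1$. Hence $0\le\partial D_j\le1$, and at most $(s+1)\sqrt n$ elements have $\partial_yD_j(Y)<1/2$.

Since $\min_j\partial_yD_j\le\partial_yT\le\max_j\partial_yD_j$, it follows that $0\le\partial T\le1$, and that at most $k(s+1)\sqrt n$ elements have $\partial_yT(Y)<1/2$. The bounds on the differences of $u$ follow from
\[
\partial_yu(X)=16\,\mathbb E[\partial_yT(X_p)]-1,\qquad\partial_y\partial_zu(X)=16p\,\mathbb E[\partial_y\partial_zT(X_p)] .
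\]
If $y\in Z(X)$, then $\partial_yT(X_p)<1/2$ with probability at least $1/2$. Therefore $|Z(X)|\le2k(s+1)\sqrt n\le n^{3/4}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rounds}}

\textbf{Choice of $O$.} For $Q\in\Q$, the set $Q\cup Z(Q)$ has at most $2n^{3/4}$ elements. By Inequality~\eqref{eq:tail}, a random $k$-set meets it in more than $q$ elements with probability at most $(2n^{-3/20})^{q+1}<n^{-(c+1)}$. Since $|\Q|\le n^{c+1}$, we may fix $O$ with
\begin{equation}\label{eq:few}
|O\cap(Q\cup Z(Q))|\le q\qquad\text{for all }Q\in\Q .
\end{equation}

\textbf{Hypotheses of Lemma~\ref{lem:plant}.} Note that $16p\le\zeta$. Let $\sigma_o=2$, which satisfies (P3). With $\triangle$ denoting symmetric difference, let
\[
v_o(X)=\min\Big\{K,\ \min_{Q\in\Q:\,o\in Q}\big(\partial_ou(Q\setminus O)+\zeta\,|X\triangle(Q\setminus O)|\big)\Big\}.
\]
Then $|\partial v_o|\le\zeta$. The function $\partial_ou$ also has differences at most $\zeta$, so $v_o$ agrees with it at $Q\setminus O$ whenever $o\in Q\in\Q$. This is (P1).

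For (P2), fix $X$. Each $o$ with $v_o(X)<2$ has a query $Q_o\ni o$ such that $\partial_ou(Q_o\setminus O)<2$ and $|X\triangle(Q_o\setminus O)|\le3/\zeta$. Fix one of these queries and call it $Q$. For any such $o$, we have $|Q\triangle(Q_o\setminus O)|\le6/\zeta+q$. Hence either $o\in Q$, or
\[
\partial_ou(Q)<2+16p\,(6/\zeta+q)=3 .
\]
In both cases $o\in Q\cup Z(Q)$, so by~\eqref{eq:few} there are at most $q=h$ such elements.

Lemma~\ref{lem:plant} now gives an instance that agrees with all answers and on which the ratio is less than $1-1/e-\eps$. \qed

\section{Superlinear Query Complexity Below $1-1/e$}\label{sec:queries}

\begin{theorem}\label{thm:queries}
Let $k$ be sufficiently large and $n\ge k^{10}$. Every deterministic algorithm for SM with ratio at least $1-1/e-1/k$ makes $\Omega(n\sqrt k/\log^9k)$ queries on some instance.
\end{theorem}

Taking $k=\lfloor1/\eps\rfloor$ gives the following.

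\begin{corollary}\label{cor:eps}
If a deterministic algorithm has ratio $1-1/e-\eps$ and makes at most $n\,\phi(\eps)$ queries for all $n$ and $k$, then $\phi(\eps)=\Omega(\eps^{-1/2}/\log^9(1/\eps))$ as $\eps\to0$.
\end{corollary}

\textbf{Overview.} The plan is that of Section~\ref{sec:rounds}, with phases of nearly $n$ queries in place of rounds. There are two new obstacles. First, a query must be answered before the rest of its phase is known. We therefore record each phase by a function $D_j$ that vanishes exactly on its queries. Second, each phase may test many elements of $O$ individually, and all of them receive a low gain at once. To satisfy (P3), we blend the phases by a soft minimum of width about $\sqrt k$. This leaves room for about $\sqrt k$ phases.

Let $L=\ln k$, and set
\[
g=\lceil L^5\rceil,\qquad\theta=\sqrt k\,L^3,\qquad\tau=3\theta L,\qquad
m=\Big\lfloor\frac n{512g}\Big\rfloor,\qquad J=\Big\lfloor\frac k{8\tau}\Big\rfloor .
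\]
The queries are split into phases $0,\dots,J-1$ of $m$ queries each, so the budget is $Jm=\Theta(n\sqrt k/L^9)$. We identify sets with their indicator vectors in $[0,1]^\N$ and write $\nabla_y$ for a partial derivative. Bounds on first and second partial derivatives imply the same bounds on first and second differences.

\subsection{Recording a Phase}

Consider the small queries of a completed phase. Let $W$ initially hold the elements that lie in more than $s$ of them; there are at most $m$ such elements. Then, while one of these queries has $0<|Q\setminus W|<g$, add its elements to $W$. Each query is used at most once, so $|W|\le m+mg\le n/256$.

Call the nonempty sets $Q\setminus W$ the \emph{groups} of the phase. Every group has at least $g$ elements, and every element lies in at most $s$ groups. With $t=\lceil\ln s\rceil$, define for $x\in[0,1]^\N$, for each group $G$ and for each $y\notin W$,
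\begin{gather*}
\ell(x)=\sum_{z\notin W}x_z,\qquad d_G(x)=\sum_{z\in G}(1-x_z)+\sum_{z\notin G\cup W}x_z,\qquad
\kappa_G=\Big(1-\frac{2d_G}{|G|}\Big)_+^t,\\
\omega_y=\Big(1-\sum_{G\ni y}\kappa_G\Big)_+^3,\qquad D(x)=\sum_{z\notin W}x_z\,\omega_z(x).
\end{gather*}
Thus $D$ counts the elements outside $W$, but discounts the members of a group when $x$ is close to that group. The next lemma is proved in Appendix~\ref{apx:D}.

\begin{lemma}\label{lem:D}
The function $D$ is twice continuously differentiable and has the following properties.
1) $0\le D\le\ell$, and $D(Q)=0$ for every small query $Q$ of the phase.
2) $|\nabla D|=O(L)$ and $|\nabla^2D|=O(L^2/\max\{g,\ell\})$.
3) If $y\in W$, then $\nabla_yD=0$. If $y\notin W$ and $\kappa_G(x)=0$ for every group $G\ni y$, then $\nabla_yD(x)\ge1$.
\end{lemma}

\subsection{The Adversary}

Write $W_j,\ell_j,D_j$ for the objects of phase $j$, and let $a_j=j\tau+D_j$. We will use Lemma~\ref{lem:plant} with $q=1$ and $\eps=1/k$. A small query $Q$ in phase $i$ receives the score
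\[
u(Q)=4T_i(Q)-|Q|,\qquad T_i(Q)=-\theta\ln\Big(e^{-i\tau/\theta}+\sum_{j<i}e^{-a_j(Q)/\theta}\Big).
\]
This depends only on completed phases. We have $u(\emptyset)=0$, and the output $S$ has $u(S)\le4J\tau-k\le-k/2$.

After the run, define
\[
T=-\theta\ln\sum_{j<J}e^{-a_j/\theta},\qquad\pi_j=e^{(T-a_j)/\theta},
\]
so that $\sum_j\pi_j=1$. Let $u(S)=4T(S)-|S|$ for $S\notin\Q$.

For a small query $Q$ of phase $i$, we have $a_i(Q)=i\tau$. The terms $j>i$ in $T(Q)$ sum to at most $2k^{-3}e^{-i\tau/\theta}$, so $|T_i(Q)-T(Q)|\le2\theta k^{-3}\le k^{-2}$. Consequently,
\begin{equation}\label{eq:uT}
u(S)=4T(S)-|S|+O(k^{-2})\qquad\text{for all }S .
\end{equation}
Differentiation gives
\begin{equation}\label{eq:soft}
\nabla_yT=\sum_j\pi_j\nabla_yD_j,\qquad\nabla_y\pi_j=\pi_j\,(\nabla_yT-\nabla_yD_j)/\theta .
\end{equation}
By Lemma~\ref{lem:D}, $|\nabla T|=O(L)$ and $|\nabla^2T|=O(L^2/g+L^2/\theta)$. Hence $|\partial u|\le K$ and $|\partial^2u|\le\zeta$ for some $K=\Theta(L)$ and $\zeta=\Theta(L^{-3})$.

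\subsection{Proof of Theorem~\ref{thm:queries}}

\textbf{Choice of $O$.} Call two distinct elements \emph{linked} if they lie in a common small query, or in two intersecting groups of the same phase. There are $O(Jms^4)=O(nks^4)$ linked pairs. A random $k$-set contains one with probability $O(k^3s^4/n)=o(1)$. By Hoeffding's inequality for sampling without replacement~\cite{Hoe63}, it has more than $k/64$ elements in a given $W_j$ with probability $e^{-\Omega(k)}$. We may therefore fix $O$ with no linked pair and with $|O\cap W_j|\le k/64$ for all $j$. Let $v_o=\partial_ou$, which satisfies (P1).

\textbf{The Gains of Elements of $O$.} Fix $X\subseteq\N\setminus O$. Say that $o\in O$ is \emph{exposed} in phase $j$ if it belongs to a group $G$ of that phase with $d_G(X)<|G|/2+1$. Two disjoint groups of a phase satisfy $d_G(X)+d_{G'}(X)\ge|G|+|G'|$, so they cannot both meet this condition. Since $O$ has no linked pair, at most one of its elements is exposed in each phase. Let
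\[
w_o(X)=\sum_{j:\,o\in W_j}\pi_j(X),\qquad\xi_o(X)=\sum_{j:\,o\text{ exposed in }j}\pi_j(X).
\]
Then $\sum_o\xi_o(X)\le1$.

Consider the segment from $X$ to $X+o$. If $o\notin W_j$ and $o$ is not exposed in phase $j$, then $\kappa_G=0$ on the segment for every group $G\ni o$ of that phase. Lemma~\ref{lem:D} then gives $\nabla_oD_j\ge1$ there. By~\eqref{eq:soft}, each $\pi_j$ changes along the segment by a factor $1+O(L/\theta)$. Integrating $\nabla_oT$ and using~\eqref{eq:uT}, we obtain
\[
v_o(X)\ge3-4w_o(X)-O(L)\,\xi_o(X)-o(1).
\]
Because $\sum_o\xi_o(X)\le1$, there is $h=O(L)$ such that
\begin{equation}\label{eq:gain}
v_o(X)\ge2-4w_o(X)\qquad\text{for all but at most $h$ elements }o\in O .
\end{equation}

\textbf{A Slowly Varying Lower Bound.} The weights $w_o$ are not smooth enough for (P3), because the second derivatives of $D_j$ can be too large where $\ell_j$ is small. Fix a twice continuously differentiable $\chi:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Let $\tilde D_j=\chi(\ell_j/\theta)D_j$. By Lemma~\ref{lem:D} and the product rule,
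\[
0\le D_j-\tilde D_j\le2\theta,\qquad|\nabla\tilde D_j|=O(L),\qquad|\nabla^2\tilde D_j|=O(L^2/\theta).
\]
Define $\tilde\pi_j$ and $\tilde w_o$ as before, with $\tilde D_j$ in place of $D_j$. The first bound gives $\pi_j\le e^2\tilde\pi_j$, so $w_o\le8\tilde w_o$. The other two, together with~\eqref{eq:soft} and its derivative, give
\[
\sum_j|\nabla\tilde\pi_j|=O(L/\theta),\qquad\sum_j|\nabla^2\tilde\pi_j|=O(L^2/\theta^2).
\]

Set $\sigma_o=2-32\tilde w_o$. Then (P2) follows from~\eqref{eq:gain}. For (P3), we have
\[
\sum_{o\in O}\sigma_o=2k-32\sum_j\tilde\pi_j\,|O\cap W_j|\ge\frac{3k}2 .
\]
Moreover, $|\partial\sigma_o|=O(k^{-1/2}L^{-2})\le\sqrt{\zeta/k}$ and $|\partial^2\sigma_o|=O(k^{-1}L^{-4})\le\zeta/k$.

Finally, $K^2\le\zeta k$ and $\eps k\cdot Kh\zeta=O(1/L)$, so Condition~\eqref{eq:params} holds. Lemma~\ref{lem:plant} gives an instance that agrees with all answers and on which the ratio is less than $1-1/e-1/k$. \qed

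\section{Concluding Remarks}

For $n\ge k^{10}$, greedy has the optimal deterministic query complexity for its ratio, and the optimal deterministic adaptivity even for ratio $1-1/e$. The accuracy parameter in deterministic linear-time algorithms has a cost that randomization avoids.

Three questions remain. We have not determined the deterministic query complexity at ratio $1-1/e$; it lies between $n\sqrt k/\log^9k$ and $nk$, and the square root in our bound comes from the smoothness required in (P3). Corollary~\ref{cor:eps} uses instances with $k$ about $1/\eps$, so the cost could be lower when $k$ is much larger. Lastly, our bounds do not exclude a deterministic algorithm with the guarantees of LS+PGB for fixed $\eps$.

\appendix

\section{Proof of Lemma~\ref{lem:plant}}\label{apx:plant}

In this appendix, implied constants depend only on $q$, and $c_q$ is taken small relative to them. Condition~\eqref{eq:params} and $\eps k\ge1$ imply
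\begin{equation}\label{eq:conseq}
\frac1k\le\frac{K^2}k\le\zeta\le c_q,\qquad Kh\le c_qk,\qquad\delta Kk=O(c_q),\qquad\delta Kh\zeta=O(c_q/k^2).
\end{equation}
In particular, $k\ge1/c_q$ is large. Throughout, $X\subseteq\N\setminus O$, $A\subseteq O$ and $b=|A|$, and $y,z$ denote elements outside $O$.

\subsection{Construction}

Let $\mathrm{top}_q$ denote the sum of the $q$ largest members of a collection, or of all members if there are fewer. Define
\[
B(X,A)=\sum_{o\in A}\big(K+\min\{v_o(X),\sigma_o(X)\}\big)+\mathrm{top}_q\big\{(v_o(X)-\sigma_o(X))_+:o\in A\big\}.
\]
As a function of $A$, this is monotone and submodular, with marginal values in $[0,2K]$. If $b\le q$, it equals $\sum_{o\in A}(K+v_o(X))$. By (P2) and (P3), $B(X,O)\ge Kk+3k/2-2Kh\ge(K+1.4)k$. Therefore
\begin{equation}\label{eq:sat}
B(X,A)\ge(K+1)k\qquad\text{whenever } b\ge k-k/(10K).
\end{equation}

Let $\Psi$ be the concave function with $\Psi(0)=0$ whose derivative is $1$ up to $(K-1)k$, falls linearly to $0$ at $(K+1)k$, and is $0$ afterwards. Then $\Psi\le Kk$, with equality from $(K+1)k$ on, and $\Psi'$ has Lipschitz constant $1/(2k)$. Let
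\[
U_0(b)=\begin{cases}\lambda^b& b\le q+1,\\ \lambda^{q+1}\big(1-(b-q-1)/k\big)& b>q+1.\end{cases}
\]
This sequence is convex, and $U_0(b+2)-2U_0(b+1)+U_0(b)=\lambda^b/k^2$ for $b\le q$. Now define
\[
U(X,A)=U_0(b)+\delta Kb-\delta\Psi(B(X,A))+E(X,A),\qquad R(X\cup A)=r(X)\,U(X,A).
\]
Here $E(X,A)=0$ unless $X\cup A\in\Q$, in which case $E$ is chosen so that $R(X\cup A)=r(X\cup A)$. Note that $E(X,\emptyset)=0$ and $R(X)=r(X)$.

We claim that $|E|=O(\delta\zeta)$. If $X\cup A\in\Q$, then $b\le q$, so $U=\lambda^b-\delta\sum_{o\in A}v_o(X)+E$. By (P1) and $|\partial^2u|\le\zeta$, we have $u(X\cup A)-u(X)=\sum_{o\in A}v_o(X)+O(\zeta)$. Hence
\[
\frac{r(X\cup A)}{r(X)}=\lambda^b-\delta\sum_{o\in A}v_o(X)+O\big(\delta\zeta+\delta K/k+\delta^2K^2\big),
\]
and the error is $O(\delta\zeta)$ by~\eqref{eq:conseq}.

\subsection{Estimates}

\textbf{The Factor $r$.} Let $\alpha_y=1-r(X+y)/r(X)=1/k+O(\delta K)$. By~\eqref{eq:conseq}, $0.9/k\le\alpha_y\le1.1/k$. Also,
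\begin{equation}\label{eq:d2r}
\frac{\partial_y\partial_zr(X)}{r(X)}=\alpha_y\alpha_z+(1-\alpha_y)(1-\alpha_z)\big(e^{-\delta\,\partial_y\partial_zu(X)}-1\big)\ge\frac1{2k^2},
\end{equation}
since $\delta\zeta=O(c_q/k^2)$.

\textbf{The Factor $U$.} Fix $A$ and take differences in $X$. Write $B=B_1+B_2$, where
\[
B_1=\sum_{o\in A}(K+\sigma_o),\qquad B_2=\mathrm{top}_q\{(v_o-\sigma_o)_+:o\in A\}-\sum_{o\in A}(\sigma_o-v_o)_+ .
\]
By (P3), $|\partial B_1|\le\sqrt{\zeta k}$ and $|\partial^2B_1|\le\zeta$. Adding an element to $X$ changes each $v_o-\sigma_o$ by at most $2\zeta$. By (P2), at most $2h$ terms of the last sum are nonzero before or after the addition. Hence $|\partial B_2|=O(h\zeta)$, and so $|\partial^2B_2|=O(h\zeta)$ too. Since $h\zeta\le1\le\sqrt{\zeta k}$,
\[
|\partial B|=O(\sqrt{\zeta k}),\qquad|\partial^2\Psi(B)|\le\max|\partial^2B|+\frac{\max|\partial B|^2}{2k}=O(h\zeta).
\]
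Including the term $E$, we obtain
\begin{equation}\label{eq:dU}
|\partial U|=O(\delta\sqrt{\zeta k}),\qquad|\partial^2U|=O(\delta h\zeta).
\end{equation}
Finally, $U_0(b)\ge\lambda^{q+1}(1-b/k)$ and $\Psi\le Kk$, so
\begin{equation}\label{eq:Ulow}
U\ge(1-b/k)(\lambda^{q+1}-\delta Kk)-|E|\ge0.9\,(1-b/k)-|E| .
\end{equation}

\subsection{Supermodularity and Monotonicity}

\textbf{Two Elements Outside $O$.} Suppose first that $b\ge k-k/(10K)$. Then $E=0$, and by~\eqref{eq:sat} the value $U$ does not depend on $X$. It is nonnegative by~\eqref{eq:Ulow}, so~\eqref{eq:d2r} gives the claim.

Otherwise, $U\ge1/(20K)$ by~\eqref{eq:Ulow}. Omitting the argument $A$, we have
\begin{align*}
\partial_y\partial_z(rU)(X)={}&U(X)\,\partial_y\partial_zr(X)+\partial_yU(X)\,\partial_zr(X+y)\\
&+\partial_zU(X)\,\partial_yr(X+z)+r(X+y+z)\,\partial_y\partial_zU(X).
\end{align*}
The first term is at least $r(X)/(40Kk^2)$. By~\eqref{eq:dU} and~\eqref{eq:conseq}, the other three are at most
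\[
r(X)\cdot O\big(\delta\sqrt{\zeta/k}+\delta h\zeta\big)=r(X)\cdot O(\delta h\zeta)=r(X)\cdot O\big(c_q/(Kk^2)\big)
\]
in absolute value. The sum is therefore positive.

\textbf{One Element of $O$.} Fix $o\in O\setminus A$. Let $\mu(X)=U(X,A)-U(X,A+o)$ and $\beta(X)=B(X,A+o)-B(X,A)\in[0,2K]$. Then, with $B=B(X,A)$,
\[
\mu(X)=U_0(b)-U_0(b+1)-\delta K+\delta\big(\Psi(B+\beta)-\Psi(B)\big)+O(\delta\zeta)\ge\frac1{2k}.
\]
The function $\beta$ consists of the term for $o$ and a difference of two $\mathrm{top}_q$ terms, so $|\partial\beta|=O(\zeta)$. The expression $\Psi(B+\beta)-\Psi(B)$ has Lipschitz constant $1$ in $\beta$ and $K/k$ in $B$. It follows that
\[
|\partial\mu|=\delta\cdot O\big(\zeta+K\sqrt{\zeta/k}\big)=O(\delta\zeta)=O(c_q/k^2).
\]
Thus $\mu(X+y)-\mu(X)\le\alpha_y\mu(X+y)$, which rearranges to $r(X+y)\mu(X+y)\le r(X)\mu(X)$. This is the inequality $\partial_y\partial_oR\ge0$.

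\textbf{Two Elements of $O$.} For fixed $X$, the function $\Psi(B(X,\cdot))$ is submodular, since $\Psi$ is concave and nondecreasing and $B(X,\cdot)$ is monotone and submodular. The term $\delta Kb$ is modular and $U_0$ is convex. The term $E$ enters a second difference at $A$ only if $b\le q$. There it contributes $O(c_q/k^2)$, while $U_0$ contributes $\lambda^b/k^2\ge1/(2k^2)$.

\textbf{Monotonicity.} Since $\mu>0$, we have $\partial_oR<0$. By~\eqref{eq:sat}, $U(X,O)=U_0(k)$. Supermodularity then gives $\partial_yR(X\cup A)\le\partial_yR(X\cup O)=U_0(k)\,\partial_yr(X)<0$.

\subsection{The Three Properties}

Let $f=1-\max\{R,\eta\}$. Property 1 holds by the choice of $E$. If $|S|>s$, then $R(S)\le r(S\setminus O)\le(1-1/(2k))^{s-k}\le\eta$, which is Property 2.

For Property 3, note that $R(O)=U_0(k)\le(q+1)/k$, so $f(O)\ge1-(q+1)\eps$. If $|S|=k$ and $u(S)\le-k/2$, then
\[
r(S)\ge\lambda^ke^{\delta k/2}\ge\frac1e\Big(1-\frac1k\Big)\big(1+4(q+2)\eps\big)>\frac1e+(q+2)\eps,
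\]
where the last step uses $1/k\le\eps$ and $k\ge10$. For $S\in\Q$, we conclude that
\[
f(S)<1-1/e-(q+2)\eps\le(1-1/e-\eps)f(O).\tag*{\qed}
\]

\section{Proof of Lemma~\ref{lem:D}}\label{apx:D}

The function $D$ is twice continuously differentiable because each $d_G$ is affine and all exponents are at least $3$.

\textbf{Property 1.} We have $0\le\omega_y\le1$, so $0\le D\le\ell$. If $Q\subseteq W$, then $D(Q)=0$. Otherwise $G=Q\setminus W$ is a group and $d_G(Q)=0$. Then $\kappa_G(Q)=1$, so $\omega_y(Q)=0$ for all $y\in G$, and again $D(Q)=0$.

\textbf{Property 2.} Fix $x$, and let $M=\max\{g,\ell(x)\}$. If $\kappa_G(x)=0$, then the first and second derivatives of $\kappa_G$ vanish at $x$. If $\kappa_G(x)>0$, then $\ell(x)-|G|\le d_G(x)<|G|/2$, and hence $|G|\ge2M/3$. In both cases, for $i=1,2$,
\[
|\nabla^i\kappa_G|\le(3t/M)^i\,\kappa_G^{1-i/t}.
\]

Fix $y\notin W$. If $\sum_{G\ni y}\kappa_G\ge1$, the first and second derivatives of $\omega_y$ vanish. Otherwise, since $y$ lies in at most $s$ groups, H\"older's inequality gives
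\[
\sum_{G\ni y}\kappa_G^{1-i/t}\le s^{i/t}\le e^i .
\]
As $t=O(L)$, it follows that $|\nabla\omega_y|=O(L/M)$ and $|\nabla^2\omega_y|=O(L^2/M^2)$. Derivatives in coordinates of $W$ are zero, and for $y,y'\notin W$,
\[
\nabla_yD=\omega_y+\sum_{z\notin W}x_z\nabla_y\omega_z,\qquad
\nabla_y\nabla_{y'}D=\nabla_{y'}\omega_y+\nabla_y\omega_{y'}+\sum_{z\notin W}x_z\nabla_y\nabla_{y'}\omega_z .
\]
Since $\sum_{z\notin W}x_z\le M$ and $L\le M$, these are $O(L)$ and $O(L^2/M)$, respectively.

\textbf{Property 3.} The function $D$ does not depend on the coordinates in $W$. Let $y\notin W$, and suppose $\kappa_G(x)=0$ for all $G\ni y$. Then $\omega_y(x)=1$, and $\nabla_y\kappa_G(x)=0$ for these groups. For a group $G\not\ni y$, the distance $d_G$ increases with $x_y$, so $\nabla_y\kappa_G\le0$. Hence $\nabla_y\omega_z(x)\ge0$ for every $z$, and $\nabla_yD(x)\ge1$. \qed

\end{document}
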